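\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}{Fact}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newenvironment{Proof}{\par\noindent{\em Proof}. }{\hfill $\Box$\par\vspace{2mm}}
\newenvironment{lproof}[1]{\par\vspace{2mm}\noindent{\em #1.} }{\hfill $\Box$\par\vspace{2mm}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\CP}{{\mathbf C}{\mathbf P}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\head}[1]{\par\vspace{2mm}\noindent{\bf #1}}

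\title{The Yamabe constants of Einstein $4$-orbifolds, total $Q$-curvature,
and $L^2$-harmonic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-14mm}

\begin{abstract}
We determine the second largest critical value of the normalized
Einstein-Hilbert functional in dimension four. Among all compact Einstein
$4$-manifolds and $4$-orbifolds with isolated singularities, normalized by
$\Ric=3g$, the Fubini-Study metric on $\CP^2$ has the largest volume after the
round sphere. Every other one has volume less than $0.726\Vol(S^4)$.
We also prove a sharp conformal sphere theorem: a closed $4$-manifold with
positive Yamabe constant and total $Q$-curvature at least $6\pi^2$ is
diffeomorphic to $S^4$ or conformal to the Fubini-Study $\CP^2$.
Both results follow from a lower bound for $\|W^+\|_{L^2}$ which grows with
$b_2^+$. It is proved by a Bochner argument applied to all self-dual harmonic
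$2$-forms at once, with a matrix-valued conformal factor as the weight.
We conclude with an explicit volume gap for complete Ricci-flat $5$-manifolds.
\end{abstract}

\section{Introduction}\label{int}
This paper concerns the largest values which the Yamabe constant can take at an
Einstein metric in dimension four. The underlying space is an arbitrary compact
connected manifold, or an orbifold with finitely many singular points, and no
assumption is made on its topology.

\head{\ref{int}.1. Critical values of the Einstein-Hilbert functional.}
For such a space $M$, consider
$$
I(g)=\frac{\int_M R_g\,d\sigma_g}{\Vol_g(M)^{1/2}},\qquad
Y_C(M)=\inf_{g\in C}I(g),\qquad Y(M)=\sup_C Y_C(M),
$$
where $C$ runs over the conformal classes. The critical points of $I$ are the
Einstein metrics; for orbifolds, see Akutagawa-Botvinnik
\cite[Proposition~2.1]{AB}. If $\Ric_g=3g$, then $I(g)=12\Vol_g(M)^{1/2}$. By
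Bishop's inequality, the largest critical value is therefore
$Y(S^4)=8\sqrt6\,\pi$. The natural candidate for the next one is
$Y(\CP^2)=12\sqrt2\,\pi$ (see \cite{Le} for this value), which corresponds to the
volume $\frac34\Vol(S^4)$; compare the table of densities in \cite{CHI}.

The known sharp results in this direction restrict the topology.
Gursky \cite{G3} showed that a non-round Einstein metric on $S^4$ has at most one
third of the round volume; see also \cite{AES}. The estimates of \cite{G1,GL2}
apply when $\min\{b_2^+,b_2^-\}\leq1$. Gursky-LeBrun \cite{GL1} bounded $Y(M)$ for
definite manifolds by means of a harmonic spinor, and this method was carried
over to orbifolds and cylindrical manifolds in \cite{AB}. Those bounds grow with
$b_2$, and say nothing once $b_2\geq4$. For arbitrary topology, Anderson's theorem
\cite{An} gives a gap below $\Vol(S^4)$, but not its size. We prove the following
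(Theorem~\ref{TA}).
\vspace{1mm}

\noindent{\bf Theorem A.} {\sl Let $(M,g)$ be a compact connected Einstein
$4$-orbifold with finitely many (possibly no) singular points, and with
$\Ric_g=3g$. Suppose that it is isometric neither to the round $S^4$ nor to the
Fubini-Study $\CP^2$. Then
$$
\Vol_g(M)<0.726\,\Vol(S^4)<\tfrac34\Vol(S^4)=\Vol(\CP^2).
$$
If moreover $b_2(M)\leq27$, then $\Vol_g(M)\leq\frac23\Vol(S^4)$, with equality
only for the standard $S^2\times S^2$.}
\vspace{1mm}

\noindent
Thus every Einstein metric in dimension four, except the round sphere, has Yamabe
constant at most $12\sqrt2\,\pi$, and equality characterizes $\CP^2$.

\head{\ref{int}.2. The total $Q$-curvature.}
The Einstein condition enters mainly through one conformal invariant. For a closed
$4$-manifold $M$ and a metric $g\in C$ with trace-free Ricci tensor $E_g$, set
$$
\cS_C(M):=\int_M\left(R_g^2-12|E_g|^2\right)d\sigma_g=48\int_MQ_g\,d\sigma_g .
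$$
Here the $Q$-curvature is normalized so that its integral over $S^4$ is $8\pi^2$.
Gursky \cite{G2} proved that $\int_MQ_g\,d\sigma_g\leq8\pi^2$ when $Y_C(M)>0$, with
equality only for the round class. The sphere theorem of Chang-Gursky-Yang
\cite{CGY} and the gap theorem of Chang-Qing-Yang \cite{CQY} require in addition a
bound on the Weyl energy. No such bound is needed in our next result
(Theorem~\ref{TB}).
\vspace{1mm}

\noindent{\bf Theorem B.} {\sl Let $M$ be a closed connected $4$-manifold and $g$
a metric with $Y_{[g]}(M)>0$ and $\int_MQ_g\,d\sigma_g\geq6\pi^2$. Then either $M$ is
diffeomorphic to $S^4$, or $(M,g)$ is conformally equivalent to the Fubini-Study
$\CP^2$.}
\vspace{1mm}

\noindent
The constant is sharp, since $\CP^2$ has total $Q$-curvature $6\pi^2$.

\head{\ref{int}.3. Harmonic $2$-forms and the Weyl curvature.}
Both theorems rest on the main result of Section~\ref{s3} (Theorem~\ref{TC}). We
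regard $W^+$ as an endomorphism of $\Lambda^+$, with $|W^+|^2=\tr (W^+)^2$.
\vspace{1mm}

\noindent{\bf Theorem C.} {\sl Let $M$ be a closed connected oriented $4$-manifold
with $b_2^+(M)\geq1$, and $C$ a conformal class with $Y_C(M)>0$ and
$\cS_C(M)\geq0$. Then}
$$
\sqrt{24}\,\|W^+\|_{L^2}\ \geq\ \frac{17}{100}\,Y_C(M)
+\frac{83}{100}\sqrt{b_2^+(M)\,\cS_C(M)}\ .
$$

Gursky \cite{G1} obtained the case $b_2^+=1$ from a single harmonic form.
Gursky-Kelleher-Streets \cite{GKS} bounded $b_2^+$ in terms of
$\|W^+\|^2_{L^2}/Y_C(M)^2$ by a Cwikel-Lieb-Rozenblum argument. For our purpose the
size of the constant is decisive. By the Gauss-Bonnet formula,
$\|W^+\|_{L^2}^2$ itself grows linearly with the Betti numbers, and Theorems~A and~B
need the coefficient $0.83$ to exceed $\sqrt{2/3}=0.816\ldots$

The proof goes as follows. Let $\omega_1,\dots,\omega_N$ be a basis of the self-dual
harmonic forms, and let $\LL_g=-6\Delta_g+R_g$. We solve
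$\LL_gf_{ij}=\la\omega_i,\omega_j\ra$. The solution $f$ is a positive definite matrix
at every point, even though the forms span a space of dimension at most three
there. We use $f^{-1}$ as a weight in the Bochner formula. A matrix version of the
conformal invariance of $\cS_C(M)$ then produces one copy of $\cS_C(M)$ for each
form (Proposition~\ref{matrix}). The difficulty is that the derivatives of $f$ do
not commute, so that the refined Kato inequality fails by a commutator term. We
show that the same commutators appear with a favorable sign in
Proposition~\ref{matrix}, and that this suffices to absorb the error.

The choice of $f$ is suggested by the ADHM construction on $\R^4$, where the
density of the harmonic spinors is the Laplacian of a matrix-valued function
(cf.~\cite{CG}). The choice of the metric $g\in C$ uses the modified scalar
curvature of \cite{G3,GL1}, as in \cite{AB}.

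\head{\ref{int}.4. Examples and an application.}
In Section~\ref{s5} we compare the estimates with known Einstein metrics. We also
apply Theorem~A to cross-sections of Ricci-flat cones (Theorem~\ref{TD}).
\vspace{1mm}

\noindent{\bf Theorem D.} {\sl A complete connected Ricci-flat $5$-manifold whose
asymptotic volume ratio is at least $0.726$ is isometric to $\R^5$.}

\head{\ref{int}.5. The plan of the paper.}
Section~\ref{s2} contains the integral identity for matrix-valued conformal
factors. Theorem~C is proved in Section~\ref{s3}, and Theorems~A and~B in
Section~\ref{s4}. Section~\ref{s5} gives the examples and Theorem~D.

\section{Matrix-valued conformal factors}\label{s2}
\head{\ref{s2}.1. Notation and known facts.}
Until Section~\ref{s4}.2, $M$ is a closed connected smooth $4$-manifold. Greek
indices refer to an orthonormal frame and are summed when repeated, and
$\Delta=\nabla_\mu\nabla_\mu$. Integrals are taken over $M$ with respect to
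$d\sigma_g$. We write $\cS=\cS_C(M)$, $Y=Y_C(M)$ and $b^\pm=b_2^\pm(M)$.

\begin{Fact}\label{GB}{\rm (Gauss-Bonnet and signature formulas; cf.~\cite{Be})}
If $M$ is oriented, then
$$
\cS+48\|W^+\|_{L^2}^2=96\pi^2(2\chi+3\tau)=96\pi^2\,(4-4b_1+5b^+-b^-).
$$
In particular, $\cS$ depends only on the conformal class.
\end{Fact}

\begin{Fact}\label{SY}{\rm (cf.~\cite{G2})}
If $Y>0$, then $\cS\leq Y^2\leq384\pi^2$.
\end{Fact}
Indeed, a Yamabe metric satisfies $\cS\leq\int R^2=Y^2$, and the second inequality
is Aubin's \cite{Au}. If $\Ric_g=3g$, then $Y>0$ and
\begin{equation}\label{SV}
\cS=144\Vol_g(M),\qquad \frac{\cS}{384\pi^2}=\frac{\Vol_g(M)}{\Vol(S^4)}\ .
\end{equation}

\head{\ref{s2}.2. An integral identity.}
Let $f$ be a smooth map from $M$ to the positive definite symmetric $N\times N$
matrices. We call a matrix $U$ \emph{$f$-symmetric} or \emph{$f$-skew} if $fU$ is
symmetric or skew-symmetric, and set $|U|^2=\tr U^2$ or $|U|^2=-\tr U^2$,
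respectively. Put
$$
B_\mu:=f^{-1}\nabla_\mu f,\qquad
S_{\mu\nu}:=\tfrac12(B_\mu B_\nu+B_\nu B_\mu),\qquad
H_{\mu\nu}:=f^{-1}\nabla_\mu\nabla_\nu f-S_{\mu\nu}.
$$
These matrices are $f$-symmetric, the commutators $[B_\mu,B_\nu]$ are $f$-skew, and
\begin{equation}\label{dB}
\nabla_\mu B_\nu=H_{\mu\nu}-\tfrac12[B_\mu,B_\nu].
\end{equation}
We also set
$$
S:=S_{\mu\mu},\qquad H:=H_{\mu\mu}=\nabla_\mu B_\mu,\qquad
P:=f^{-1}\Delta f=H+S,
$$
$$
K:=f^{-1}\LL_gf=R\Id-6P,\qquad
c:=\frac14\sum_{\mu,\nu}|[B_\mu,B_\nu]|^2 .
$$
Replacing $f$ by $A^TfA$, for a constant invertible matrix $A$, conjugates all these
matrices by $A$. So in a pointwise computation we may assume that $f=\Id$ at the
point in question. Then the norms above are the usual Euclidean ones.

\begin{Proposition}\label{matrix}
For any metric $g$ and any $f$ as above,
$$
\int|K|^2=N\cS+96\int c+48\int|U_{\mu\nu}|^2\ \geq\ N\cS+96\int c,
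$$
where
$U_{\mu\nu}:=H_{\mu\nu}-S_{\mu\nu}-\frac14(H-S)\delta_{\mu\nu}-\frac12E_{\mu\nu}\Id$.
\end{Proposition}
\begin{Proof}
We need four identities. First, two integrations by parts and the Ricci identity
give
$$
\int\tr(\nabla_\mu B_\mu\nabla_\nu B_\nu)
=\int\tr(\nabla_\mu B_\nu\nabla_\nu B_\mu)+\Ric_{\mu\nu}\tr(B_\mu B_\nu).
$$
By (\ref{dB}), $\tr(\nabla_\mu B_\nu\nabla_\nu B_\mu)=|H_{\mu\nu}|^2+c$. Hence
\begin{equation}\label{i1}
\int|H_{\mu\nu}|^2=\int\Big(|H|^2-c-E_{\mu\nu}\tr S_{\mu\nu}-\frac R4\tr S\Big).
\end{equation}
Second, $\nabla_\mu\tr(B_\mu B_\nu B_\nu)=\tr(HS)+2\tr(H_{\mu\nu}S_{\mu\nu})$, so that
\begin{equation}\label{i2}
2\int\tr(H_{\mu\nu}S_{\mu\nu})=-\int\tr(HS).
\end{equation}
Third, with $q=\tr(B_\mu B_\nu B_\mu B_\nu)$ we have
$|S_{\mu\nu}|^2=\frac12(|S|^2+q)$ and $c=\frac12(|S|^2-q)$. Thus
\begin{equation}\label{i3}
|S_{\mu\nu}|^2=|S|^2-c .
\end{equation}
Fourth, $\tr H_{\mu\nu}=\nabla_\mu\nabla_\nu\log\det f$ and
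$\nabla_\mu E_{\mu\nu}=\frac14\nabla_\nu R$. Therefore
\begin{equation}\label{i4}
\int E_{\mu\nu}\tr H_{\mu\nu}=\frac14\int R\tr H .
\end{equation}
Since $E$ is trace-free,
$$
|U_{\mu\nu}|^2=|H_{\mu\nu}-S_{\mu\nu}|^2-\frac14|H-S|^2
-E_{\mu\nu}\tr(H_{\mu\nu}-S_{\mu\nu})+\frac N4|E|^2 .
$$
We integrate and insert (\ref{i1})--(\ref{i4}). The two terms
$E_{\mu\nu}\tr S_{\mu\nu}$ cancel, and
$$
|H|^2+\tr(HS)+|S|^2-\tfrac14|H-S|^2=\tfrac34|P|^2 .
$$
We obtain
$$
\int|U_{\mu\nu}|^2=\int\Big(\frac34|P|^2-\frac R4\tr P-2c+\frac N4|E|^2\Big).
$$
Now multiply by $48$ and use $|K|^2=NR^2-12R\tr P+36|P|^2$.
\end{Proof}

\begin{Remark}{\rm For $N=1$ we have $c=0$, and the identity says that $\cS$ takes
the same value for $g$ and for $f^2g$. For an Einstein metric $g$, it is the familiar
proof that $g$ minimizes $\int R^2$ in its conformal class.}
\end{Remark}

\section{$L^2$-harmonic $2$-forms and the Yamabe constant}\label{s3}
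In this section $M$ is oriented, $N:=b^+\geq1$, and $C$ is a conformal class with
$Y>0$. We write $W=W^+$ and $\|W\|=\|W^+\|_{L^2}$. For every $g\in C$, a self-dual
harmonic form satisfies the Weitzenb\"ock formula
\begin{equation}\label{WB}
\nabla^*\nabla\omega=2W(\omega)-\frac R3\,\omega .
\end{equation}
Since $C$ contains a metric with $R>0$, this shows that $W\not\equiv0$.

\head{\ref{s3}.1. Modified scalar curvature.}
The following lemma is standard (cf.~\cite[Section~2]{GL1}).

\begin{Lemma}\label{gauge}
If $0<\lambda<Y/\|W\|$, there is a smooth metric $g\in C$ with
$R_g>\lambda|W|_g$ everywhere.
\end{Lemma}
\begin{Proof}
Fix $g_0\in C$. For $u\not\equiv0$, H\"older's inequality gives
$$
\int\left(6|du|^2+(R_{g_0}-\lambda|W|_{g_0})u^2\right)d\sigma_{g_0}
\geq(Y-\lambda\|W\|)\,\|u\|_{L^4}^2>0 .
$$
So the first eigenvalue of $\LL_{g_0}-\lambda|W|_{g_0}$ is positive. The potential is
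Lipschitz, so a first eigenfunction is of class $C^2$, and it can be taken positive.
Approximating it in $C^2$, we find a smooth $u>0$ with
$\LL_{g_0}u>\lambda|W|_{g_0}u$. The metric $g=u^2g_0$ has $R_g=u^{-3}\LL_{g_0}u$ and
$|W|_g=u^{-2}|W|_{g_0}$.
\end{Proof}

\noindent{\bf Convention.} For the rest of this section we fix such $\lambda$ and
$g$. In particular, $R>0$.

\head{\ref{s3}.2. The potential of the harmonic forms.}
Let $\omega_1,\dots,\omega_N$ be a basis of the self-dual harmonic $2$-forms. Define
symmetric matrix functions $\rho$ and $f$ by
$$
\rho_{ij}:=\la\omega_i,\omega_j\ra,\qquad \LL_gf_{ij}=\rho_{ij}.
$$
For $0\neq v\in\R^N$, the function $\LL_g(v^Tfv)=|\sum v_i\omega_i|^2$ is nonnegative
and not identically zero. By the strong maximum principle, $v^Tfv>0$ everywhere.
Hence $f$ is positive definite, and Section~\ref{s2}.2 applies with $K=f^{-1}\rho$.
Set
$$
T:=\sum_{i,j}(f^{-1})_{ij}\,\omega_i\otimes\omega_j .
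$$
This is a positive semi-definite symmetric endomorphism of $\Lambda^+$, independent
of the basis. Let $e$ denote the second elementary symmetric function of its three
eigenvalues, and $T^\circ$ its trace-free part. Since $(\tr T)^2=|T|^2+2e$, we have
\begin{equation}\label{T0}
|T^\circ|^2=\tfrac23\left(|T|^2-e\right).
\end{equation}

Fix $x\in M$, and choose the basis $\omega_i$ so that $f(x)=\Id$. Let $e^1,\dots,e^4$
be an oriented orthonormal coframe at $x$. Let $\eta_1,\eta_2,\eta_3$ be the
orthonormal basis of $\Lambda^+_x$ for which the forms $\sqrt2\,\eta_a$ are
$$
e^1\wedge e^2+e^3\wedge e^4,\qquad e^1\wedge e^3+e^4\wedge e^2,\qquad
e^1\wedge e^4+e^2\wedge e^3,
$$
and let $I_1,I_2,I_3$ be the corresponding orthogonal complex structures on $T_x^*M$.
Define vectors $\xi^a,Z^a_\mu,\Theta^a_\mu\in\R^N$ by
$$
\xi^a_i:=\la\omega_i,\eta_a\ra,\qquad
(Z^a_\mu)_i:=\la\nabla_\mu\omega_i,\eta_a\ra,\qquad
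\Theta^a_\mu:=B_\mu\xi^a .
$$
Then $T_{ab}=\la\xi^a,\xi^b\ra$ and $K=\rho=\sum_a\xi^a(\xi^a)^T$ at $x$. Consequently,
\begin{equation}\label{KT}
\tr K=\tr T,\qquad |K|=|T|,\qquad e=\sum_{a<b}|\xi^a\wedge\xi^b|^2 .
\end{equation}
The following quantities do not depend on the choices, and are smooth functions
on $M$:
\begin{equation}\label{ZTheta}
\begin{array}{c}
|Z|^2=\sum_{i,j}(f^{-1})_{ij}\la\nabla\omega_i,\nabla\omega_j\ra,\qquad
|\Theta|^2=\tr(SK),\\[2mm]
\la Z,\Theta\ra=-\sum_{i,j}\nabla_\mu(f^{-1})_{ij}\la\nabla_\mu\omega_i,\omega_j\ra .
\end{array}
\end{equation}

\begin{Lemma}\label{ints}
The following identities hold:
\begin{align}
2\int\la W,T\ra&=\int\Big(|Z|^2-\la Z,\Theta\ra+\frac R3\tr T\Big),\label{a1}\\
\int\la Z,\Theta\ra&=\int\Big(|\Theta|^2+\frac1{12}|T|^2-\frac R{12}\tr T\Big).\label{a2}
\end{align}
\end{Lemma}
\begin{Proof}
For (\ref{a1}), pair the equation (\ref{WB}) for $\omega_i$ with
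$\sum_j(f^{-1})_{ij}\omega_j$, sum over $i$, and integrate by parts.

For (\ref{a2}), the symmetry of $f^{-1}$ gives
$\la Z,\Theta\ra=-\frac12\tr(\nabla_\mu f^{-1}\,\nabla_\mu\rho)$. Moreover,
$\Delta f^{-1}=(2S-P)f^{-1}$. Hence
$$
\int\la Z,\Theta\ra=\frac12\int\tr(\Delta f^{-1}\,\rho)
=\int\Big(\tr(SK)-\frac12\tr(PK)\Big).
$$
Substitute $P=\frac16(R\Id-K)$, and use (\ref{KT}) and (\ref{ZTheta}).
\end{Proof}

\head{\ref{s3}.3. A Kato inequality with a commutator term.}
We continue to work at the point $x$. For a triple $\Xi=(\Xi^1,\Xi^2,\Xi^3)$ of
elements of $T^*_xM\otimes\R^N$, set $\kappa(\Xi):=\sum_aI_a\Xi^a$. The equations
$d^*\omega_i=0$ say that $\kappa(Z)=0$.

\begin{Lemma}\label{comm}
The number $J:=|\Theta|^2-|\kappa(\Theta)|^2$ satisfies $J\leq|\Theta|^2$ and
$|J|\leq2\sqrt{c\,e}$.
\end{Lemma}
\begin{Proof}
The first inequality is clear. For the second, put
\begin{gather*}
F_1=[B_1,B_2]+[B_3,B_4],\qquad F_2=[B_1,B_3]+[B_4,B_2],\\
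F_3=[B_1,B_4]+[B_2,B_3].
\end{gather*}
These are skew-symmetric matrices. Let $(a,b,d)$ be a cyclic permutation of
$(1,2,3)$. Since $I_aI_b=\pm I_d$ and the $B_\mu$ are symmetric,
$$
\la I_a\Theta^a,I_b\Theta^b\ra
=\pm(I_d)_{\mu\nu}\la B_\mu\xi^a,B_\nu\xi^b\ra=\pm\la\xi^a,F_d\,\xi^b\ra .
$$
A skew-symmetric matrix $F$ satisfies
$|\la\xi,F\xi'\ra|\leq2^{-1/2}|F|\,|\xi\wedge\xi'|$. Since
$J=-2\sum_{a<b}\la I_a\Theta^a,I_b\Theta^b\ra$, the Cauchy-Schwarz inequality and
(\ref{KT}) give
$$
|J|\leq\sqrt2\,\Big(\sum_d|F_d|^2\Big)^{1/2}e^{1/2}.
$$
The cross terms in $\sum_d|F_d|^2$ add up to
$$
-2\tr\Big(B_1\big([B_2,[B_3,B_4]]+[B_3,[B_4,B_2]]+[B_4,[B_2,B_3]]\big)\Big),
$$
which vanishes by the Jacobi identity. Thus
$\sum_d|F_d|^2=\sum_{\mu<\nu}|[B_\mu,B_\nu]|^2=2c$.
\end{Proof}

\begin{Lemma}\label{Kato}
Let $\alpha$ be a real number with $(\alpha+\frac12)^2\leq3\alpha$. Then, at every
point,
$$
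|Z|^2-\la Z,\Theta\ra\ \geq\
2\alpha\left(\la Z,\Theta\ra-|\Theta|^2\right)-2(\alpha-\tfrac12)^2\sqrt{c\,e}\ .
$$
\end{Lemma}
\begin{Proof}
Let $\Theta'$ be the orthogonal projection of $\Theta$ to the kernel of $\kappa$. Since
$\kappa\kappa^*=3\Id$,
$$
|\Theta'|^2=|\Theta|^2-\tfrac13|\kappa(\Theta)|^2=\tfrac23|\Theta|^2+\tfrac13J .
$$
Put $s=\alpha+\frac12$. As $\kappa(Z)=0$, we have $\la Z,\Theta'\ra=\la Z,\Theta\ra$. So
$|Z-s\Theta'|^2\geq0$ yields
$$
|Z|^2-\la Z,\Theta\ra-2\alpha\left(\la Z,\Theta\ra-|\Theta|^2\right)
\geq\Big(2\alpha-\frac{2s^2}3\Big)|\Theta|^2-\frac{s^2}3J .
$$
The coefficient of $|\Theta|^2$ is nonnegative by hypothesis, and $|\Theta|^2\geq J$.
Hence the right-hand side is at least $(2\alpha-s^2)J=-(\alpha-\frac12)^2J$. Now apply
the second inequality of Lemma~\ref{comm}.
\end{Proof}

\head{\ref{s3}.4. The estimate of the Weyl curvature.}

\begin{Theorem}\label{TC}
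Suppose that $N=b^+\geq1$, $Y>0$ and $\cS\geq0$. Then
$$
\sqrt{24}\,\|W^+\|_{L^2}\geq\frac{17}{100}\,Y+\frac{83}{100}\sqrt{N\cS}\ .
$$
\end{Theorem}
\begin{Proof}
Take $\alpha=1.66$. Then
\begin{equation}\label{alpha}
(\alpha+\tfrac12)^2=4.6656<3\alpha,\qquad
(\alpha-\tfrac12)^4<1.82<\tfrac23\alpha^2 .
\end{equation}
Set
$$
{\mathcal X}=\int|T|^2,\qquad {\mathcal E}=\int e,\qquad {\mathcal C}=\int c,\qquad
{\mathcal D}={\mathcal X}-{\mathcal E},\qquad {\mathcal A}=\int\la W,T\ra .
$$
By (\ref{T0}), ${\mathcal D}=\frac32\|T^\circ\|_{L^2}^2\geq0$.

Insert Lemma~\ref{Kato} into (\ref{a1}), and then use (\ref{a2}) and the
Cauchy-Schwarz inequality. This gives
$$
2{\mathcal A}\geq\frac{2-\alpha}6\int R\tr T+\frac\alpha6{\mathcal X}
-2(\alpha-\tfrac12)^2\sqrt{{\mathcal C}{\mathcal E}} .
$$
The second inequality in (\ref{alpha}) says that
$2(\alpha-\frac12)^2\leq\frac\alpha6\sqrt{96}$. On the other hand,
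Proposition~\ref{matrix} and (\ref{KT}) give ${\mathcal X}\geq N\cS+96\,{\mathcal C}$.
Therefore
$$
{\mathcal X}\geq\sqrt{({\mathcal D}+{\mathcal E})(N\cS+96\,{\mathcal C})}
\geq\sqrt{N\cS{\mathcal D}}+\sqrt{96\,{\mathcal C}{\mathcal E}} .
$$
The commutator terms cancel, and we are left with
\begin{equation}\label{key}
2{\mathcal A}\geq\frac{2-\alpha}6\int R\tr T+\frac\alpha6\sqrt{N\cS{\mathcal D}} .
\end{equation}
In particular ${\mathcal A}>0$, since $R>0$ and $T\not\equiv0$.

We now bound both terms on the right from below by multiples of ${\mathcal A}$. As $W$
is trace-free, its eigenvalues are at most $\sqrt{2/3}\,|W|$. Since $T\geq0$ and
$R>\lambda|W|$,
$$
\int R\tr T\geq\lambda\int|W|\tr T\geq\sqrt{3/2}\,\lambda\,{\mathcal A}.
$$
Also ${\mathcal A}=\int\la W,T^\circ\ra\leq\|W\|\sqrt{2{\mathcal D}/3}$, that is,
$\sqrt{{\mathcal D}}\geq\sqrt{3/2}\,{\mathcal A}/\|W\|$. Substituting in (\ref{key}) and
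dividing by ${\mathcal A}$, we obtain
$$
\sqrt{24}\,\|W\|\geq\frac{2-\alpha}2\,\lambda\|W\|+\frac\alpha2\sqrt{N\cS}\ .
$$
The numbers $\|W\|$ and $\cS$ are conformal invariants, so they do not depend on
$\lambda$. Let $\lambda\nearrow Y/\|W\|$.
\end{Proof}

\section{The gap theorems}\label{s4}
\head{\ref{s4}.1. Indefinite manifolds and the sphere theorem.}
We first combine Theorem~\ref{TC} with the Gauss-Bonnet formula.

\begin{Proposition}\label{indef}
Let $M$ be oriented, with $1\leq b^+\leq b^-$, and let $C$ be a conformal class with
$Y>0$. Set $v:=\cS/384\pi^2$.
\begin{enumerate}
\item[{\bf (1)}] We have $v<\frac{5000}{6889}<0.726$.
\item[{\bf (2)}] If $b^+\leq13$, then $v\leq\frac23$. Equality implies that $b_1=0$,
$b^+=b^-=1$ and $24\|W^+\|_{L^2}^2=\cS$.
\end{enumerate}
\end{Proposition}
\begin{Proof}
We may assume $\cS>0$. Put $t=\sqrt{b^+}\geq1$ and $x=(17+83t)/100$. Since
$Y\geq\sqrt{\cS}$ by Fact~\ref{SY}, Theorem~\ref{TC} gives
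$24\|W^+\|_{L^2}^2\geq x^2\cS$. By Fact~\ref{GB},
\begin{equation}\label{HT}
4v\,(1+2x^2)\leq4-4b_1+5b^+-b^-\leq4(1+t^2).
\end{equation}
Hence
$$
v\leq\frac{5000\,(1+t^2)}{5289+2822\,t+6889\,t^2}\ .
$$
Now {\bf (1)} follows from $5289+2822\,t>6889$. For {\bf (2)}, note that
$$
3\cdot5000\,(1+t^2)-2\,(5289+2822\,t+6889\,t^2)=2\,(t-1)(611\,t-2211).
$$
This vanishes for $t=1$, and is negative for $1<t\leq\sqrt{13}$. So $v\leq\frac23$. If
$v=\frac23$, then $t=x=1$ and both inequalities in (\ref{HT}) are equalities.
\end{Proof}

For definite manifolds we use two known results.

\begin{Fact}\label{FCGY}{\rm (Chang-Gursky-Yang \cite[Theorem~A]{CGY}, in our
normalization)} If $Y>0$ and $\cS>96\pi^2\chi(M)$, then $M$ is diffeomorphic to $S^4$
or to $\R{\mathbf P}^4$.
\end{Fact}

\begin{Fact}\label{FGL}{\rm (Gursky-LeBrun \cite[Section~5]{GL1})}
If $M$ is oriented and $b_2(M)=1$, then $Y\leq12\sqrt2\,\pi$. Equality holds only if
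$(M,C)$ is conformally equivalent to the Fubini-Study $\CP^2$.
\end{Fact}

\begin{Theorem}\label{TB}
If $Y>0$ and $\cS\geq288\pi^2$, then $M$ is diffeomorphic to $S^4$, or $(M,C)$ is
conformally equivalent to the Fubini-Study $\CP^2$.
\end{Theorem}
\begin{Proof}
A connected double cover of $M$ would have positive Yamabe constant and
$\cS\geq576\pi^2$, contrary to Fact~\ref{SY}. So $M$ is orientable, and we orient it so
that $b^+\leq b^-$. Here $v\geq\frac34$, so $b^+=0$ by Proposition~\ref{indef}. Then
Fact~\ref{GB} gives $3\leq4-4b_1-b^-$. Thus $b_1=0$ and $b^-\leq1$.

If $b^-=0$, then $\chi(M)=2$, and $M$ is diffeomorphic to $S^4$ by Fact~\ref{FCGY}. If
$b^-=1$, then $Y\geq\sqrt{\cS}\geq12\sqrt2\,\pi$, and Fact~\ref{FGL} applies.
\end{Proof}

\head{\ref{s4}.2. Einstein orbifolds.}
We recall the following.

\begin{Fact}\label{FE}
Let $(M,g)$ be a closed connected oriented Einstein $4$-manifold with $\Ric_g=3g$.
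\begin{enumerate}
\item[{\bf (1)}] {\rm (Hitchin; \cite[Theorem~13.30]{Be})} If $W^+\equiv0$, then
$(M,g)$ is isometric to $S^4$ or to the Fubini-Study $\CP^2$.
\item[{\bf (2)}] {\rm (Gursky-LeBrun \cite[Theorem~1]{GL2})} If $W^+\not\equiv0$, then
$24\|W^+\|_{L^2}^2\geq\int R^2$, with equality if and only if $\nabla W^+\equiv0$.
\end{enumerate}
\end{Fact}

\begin{Theorem}\label{TA}
Let $(M,g)$ be a compact connected Einstein $4$-orbifold with finitely many singular
points and $\Ric_g=3g$, and set $v=\Vol_g(M)/\Vol(S^4)$. Suppose that $(M,g)$ is
isometric neither to $S^4$ nor to the Fubini-Study $\CP^2$. Then $v<0.726$. If
$b_2(M)\leq27$, then $v\leq\frac23$, with equality only for the standard
$S^2\times S^2$.
\end{Theorem}
\begin{Proof}
If $M$ has a singular point with group $\Gamma$, then Bishop's inequality centered at
that point gives $v\leq1/|\Gamma|\leq\frac12$ (see \cite{Bo}). If $M$ is smooth but not
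simply connected, then Bishop's inequality on the universal cover again gives
$v\leq\frac12$. So assume that $M$ is smooth and simply connected, and orient it so
that $b^+\leq b^-$. By (\ref{SV}), $v=\cS/384\pi^2$.

Suppose that $b^+=0$. By Fact~\ref{FE}, $W^+\not\equiv0$ and
$24\|W^+\|_{L^2}^2\geq\cS$. Fact~\ref{GB} then gives $3\cS\leq384\pi^2$, that is,
$v\leq\frac13$.

Suppose that $b^+\geq1$. If $b_2\leq27$, then $b^+\leq13$. So both inequalities follow
from Proposition~\ref{indef}.

Finally, let $b_2\leq27$ and $v=\frac23$. Then $b^+=b^-=1$ and
$24\|W^+\|_{L^2}^2=\int R^2$. By Fact~\ref{FE}, $W^+$ is parallel, so
$|W^+|^2\equiv R^2/24$ and the eigenvalues of $W^+$ are at most $R/6$. By (\ref{WB}), a
nonzero self-dual harmonic form is parallel. Thus $(M,g)$ is a K\"ahler-Einstein
surface with $c_1>0$ and $c_1^2=2\chi+3\tau=8$. The one-point blow-up of $\CP^2$ has no
K\"ahler-Einstein metric, and on $\CP^1\times\CP^1$ the only one is the product metric,
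up to automorphisms. Both statements follow from Matsushima's theorem
(cf.~\cite[Chapter~11]{Be}).
\end{Proof}

Since $I(g)=8\sqrt{6v}\,\pi$, we obtain the following.

\begin{Corollary}\label{crit}
On a compact connected $4$-orbifold with finitely many singular points, the
functional $I$ has no critical value in the interval
$(12\sqrt2\,\pi,\,8\sqrt6\,\pi)$. In particular, a Yamabe invariant which lies in this
interval is not attained by an Einstein metric.
\end{Corollary}

\section{Examples}\label{s5}
\head{\ref{s5}.1. Example 1.}
Let $M$ be a K\"ahler-Einstein surface with $\Ric_g=3g$. Then $b^+=1$ and
$24\|W^+\|_{L^2}^2=Y^2=\cS=32\pi^2c_1^2$, so equality holds in Theorem~\ref{TC}. The
volume ratio is $v=c_1^2/12$. This gives
$$
v(\CP^2)=\tfrac34,\qquad v(S^2\times S^2)=\tfrac23,\qquad
v(\CP^2\#k\overline{\CP}{}^2)=\tfrac{9-k}{12}\quad(3\leq k\leq8).
$$
The first value shows that the threshold in Theorem~\ref{TB} is sharp. The hypothesis
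$Y>0$ there cannot be dropped, since a closed hyperbolic $4$-manifold has
$\cS=192\pi^2\chi$.

\begin{Remark}{\rm We do not know whether the condition $b_2\leq27$ can be removed
from the last statement of Theorem~\ref{TA}. It could be, if Theorem~\ref{TC} held with
the coefficients $1-\frac{\sqrt3}2$ and $\frac{\sqrt3}2$. The second inequality in
(\ref{alpha}) prevents our proof from reaching them. We also point out that
Corollary~\ref{crit} concerns critical values, and gives no upper bound for the Yamabe
constants of arbitrary conformal classes.}
\end{Remark}

\head{\ref{s5}.2. Example 2.}
If $(Z,h)$ is a closed Einstein $4$-manifold with $\Ric_h=3h$, then the cone $C(Z)$ is
Ricci-flat, with volume ratio $\Vol_h(Z)/\Vol(S^4)$. By Theorem~\ref{TA}, the cone over
$\CP^2$ has the largest ratio among the non-flat cones of this kind. For a complete
Ricci-flat $5$-manifold $X$, let
$$
v(X):=\lim_{r\to\infty}\frac{\Vol(B_r(p))}{\Vol(B_r(0)\subset\R^5)}
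$$
be the asymptotic volume ratio.

\begin{Theorem}\label{TD}
If $X$ is a complete connected Ricci-flat $5$-manifold with $v(X)\geq0.726$, then $X$
is isometric to $\R^5$.
\end{Theorem}
\begin{Proof}
We use the structure theory of noncollapsed limits of Ricci-flat manifolds. Tangent
cones are metric cones, and volume is continuous under convergence \cite{CC}. The
regular set is a smooth Ricci-flat manifold, on which the convergence is smooth
\cite{An,CC}. The singular set has codimension at least four \cite{CN}.

Let $C(Z)$ be a tangent cone of $X$ at infinity. Its volume ratio is $v(X)$. A tangent
cone of $C(Z)$ at a point other than the vertex has the form $\R\times C(Z')$, and has
volume ratio at least $v(X)>\frac12$ by the Bishop-Gromov inequality. Its singular set
has dimension at most one, and is invariant under translations and dilations. Hence
$Z'$ is a smooth Einstein $3$-manifold, so $Z'=S^3/\Gamma$, and the volume ratio forces
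$\Gamma$ to be trivial.

It follows that $Z$ is a smooth closed Einstein $4$-manifold with $\Ric_h=3h$ and
volume $v(X)\Vol(S^4)$. By Theorem~\ref{TA}, $Z$ is $S^4$ or $\CP^2$. Smooth convergence
on an annulus shows that $Z$ is diffeomorphic to the boundary of a compact domain in
$X$. This excludes $\CP^2$, whose Euler characteristic is odd. Thus $v(X)=1$, and $X$ is
Euclidean by the equality case of Bishop's inequality.
\end{Proof}

\begin{small}
\begin{thebibliography}{CQY}
\bibitem[AB]{AB} K. Akutagawa, B. Botvinnik, The Yamabe invariants of orbifolds and
cylindrical manifolds, and $L^2$-harmonic spinors, J. Reine Angew. Math. 574 (2004),
121--146.
\bibitem[AES]{AES} K. Akutagawa, H. Endo, H. Seshadri, A gap theorem for positive
Einstein metrics on the four-sphere, Math. Ann. 373 (2019), 1329--1339.
\bibitem[An]{An} M. T. Anderson, Convergence and rigidity of manifolds under Ricci
curvature bounds, Invent. Math. 102 (1990), 429--445.
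\bibitem[Au]{Au} T. Aubin, \'Equations diff\'erentielles non lin\'eaires et probl\`eme
de Yamabe concernant la courbure scalaire, J. Math. Pures Appl. 55 (1976), 269--296.
\bibitem[Be]{Be} A. Besse, Einstein Manifolds, Springer, 1987.
\bibitem[Bo]{Bo} J. Borzellino, Orbifolds of maximal diameter, Indiana Univ. Math. J.
42 (1993), 37--53.
\bibitem[CHI]{CHI} H.-D. Cao, R. Hamilton, T. Ilmanen, Gaussian densities and stability
for some Ricci solitons, arXiv:math/0404165.
\bibitem[CGY]{CGY} S.-Y. A. Chang, M. J. Gursky, P. Yang, A conformally invariant
sphere theorem in four dimensions, Publ. Math. IH\'ES 98 (2003), 105--143.
\bibitem[CQY]{CQY} S.-Y. A. Chang, J. Qing, P. Yang, On a conformal gap and finiteness
theorem for a class of four-manifolds, Geom. Funct. Anal. 17 (2007), 404--434.
\bibitem[CC]{CC} J. Cheeger, T. H. Colding, On the structure of spaces with Ricci
curvature bounded below I, J. Differential Geom. 46 (1997), 406--480.
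\bibitem[CN]{CN} J. Cheeger, A. Naber, Regularity of Einstein manifolds and the
codimension 4 conjecture, Ann. of Math. 182 (2015), 1093--1165.
\bibitem[CG]{CG} E. Corrigan, P. Goddard, Construction of instanton and monopole
solutions and reciprocity, Ann. Physics 154 (1984), 253--279.
\bibitem[G1]{G1} M. J. Gursky, The Weyl functional, de Rham cohomology, and
K\"ahler-Einstein metrics, Ann. of Math. 148 (1998), 315--337.
\bibitem[G2]{G2} M. J. Gursky, The principal eigenvalue of a conformally invariant
differential operator, with an application to semilinear elliptic PDE, Comm. Math.
Phys. 207 (1999), 131--143.
\bibitem[G3]{G3} M. J. Gursky, Four-manifolds with $\delta W^+=0$ and Einstein
constants of the sphere, Math. Ann. 318 (2000), 417--431.
\bibitem[GKS]{GKS} M. J. Gursky, C. L. Kelleher, J. Streets, Index-energy estimates for
Yang-Mills connections and Einstein metrics, Comm. Math. Phys. 376 (2020), 117--143.
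\bibitem[GL1]{GL1} M. J. Gursky, C. LeBrun, Yamabe invariants and spin$^c$ structures,
Geom. Funct. Anal. 8 (1998), 965--977.
\bibitem[GL2]{GL2} M. J. Gursky, C. LeBrun, On Einstein manifolds of non-negative
sectional curvature, Ann. Global Anal. Geom. 17 (1999), 315--328.
\bibitem[Le]{Le} C. LeBrun, Yamabe constants and the perturbed Seiberg-Witten
equations, Comm. Anal. Geom. 5 (1997), 535--553.
\end{thebibliography}
\end{small}
\end{document}
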